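\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\lift}{\mathrm{lift}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dlog}{dlog}
\numberwithin{equation}{section}

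\title{Mutations of toric special degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any affine log Calabi--Yau variety, we prove that the special valuations whose degeneration is a toric pair are the interior points of the chambers of a rational polyhedral fan. Every facet of a chamber lies on exactly one other chamber, and the two toric degenerations differ by a mutation of polytopes. This answers a question of Yuchen Liu. In each dimension at least three, we give an example whose chambers are not all connected by mutations.
\end{abstract}

\maketitle

\section{Introduction}

The toric degenerations of a Fano variety are expected to be governed by a combinatorial operation on polytopes. Let $M$ and $N$ be dual lattices, let $\gamma\in M$ be primitive, and let $F\subseteq\gamma^\perp\subseteq N_\bR$ be a lattice polytope. The \emph{mutation} of \cite{ACGK12} is the piecewise linear bijection
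\[
\mu_{\gamma,F}\colon M_\bR\to M_\bR,\qquad m\mapsto m-\Big(\min_{w\in F}\langle w,m\rangle\Big)\gamma .
\]
We call it \emph{nontrivial} if $F$ is not a point. For suitable compactifications of cluster varieties, the seeds give toric degenerations, and the polytopes of adjacent seeds differ by a mutation in which $F$ is a segment \cite{GHKK18,BCMN24}.

K-stability provides degenerations in a much wider setting. Let $(X,D)$ be a projective lc pair of dimension $n$ with $K_X+D\sim_\bQ0$. Assume that $D$ is reduced, that it is the support of an ample effective Cartier divisor $L$, and that $U=X\setminus D$ is klt. Then $U$ is called an \emph{affine log Calabi--Yau variety}. The cone $U^\trop$ of lc places of $(X,D)$ contains the \emph{special} valuations $u$, which induce degenerations $(X_u,D_u)$ of the same kind (see Section \ref{ss-special}). We say that a special valuation is \emph{toric} if $X_u$ is a toric variety and $D_u$ is its toric boundary.

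Liu \cite{Liu26} proved that the set of special valuations depends only on $U$. He also showed that it can be complicated: it need not be locally closed on the simplices of any finite triangulation of the dual complex. In \cite[Section 6]{Liu26} he asked whether its top-dimensional geodesic chambers, which come from toric degenerations, can be described by mutations.

\subsection{Main theorems}
Put $A_d=H^0(X,dL)\subseteq\cO(U)$. Any two valuations $v,u$ are diagonalized by a common basis of $A_d$. The \emph{geodesic} from $v$ to $u$ is obtained by giving this basis the weights $(1-s)v+su$, for $0\le s\le1$. Let $v\in U^\trop$ be special of rational rank $n$. Its \emph{chamber} $\sigma$ is the set of valuations $u$ for which this geodesic is induced, on all $A_d$ with $d$ sufficiently divisible, by a path of valuations $u_s$. We write $M_\sigma\cong\bZ^n$ for the value group of $v$.

\begin{thm}[Chamber structure]\label{thm-fan}
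Let $U$ be an affine log Calabi--Yau variety of dimension $n$.
\begin{enumerate}
\item Each chamber $\sigma$ consists of special valuations in $U^\trop$, and is naturally an $n$-dimensional closed rational polyhedral cone in $\Hom(M_\sigma,\bR)$.
\item The toric special valuations are exactly the interior points of the chambers. All interior points of $\sigma$ degenerate $(X,L)$ to the polarized toric variety of one rational polytope $P_\sigma\subseteq(M_\sigma)_\bR$.
\item Any two chambers meet in a common face. The chambers do not depend on the choice of $(X,D,L)$.
\end{enumerate}
\end{thm}

\begin{thm}[Mutation]\label{thm-mutation}
Let $\tau$ be a facet of a chamber $\sigma$, with primitive inward normal $\gamma\in M_\sigma$.
\begin{enumerate}
\item Exactly one other chamber $\sigma'$ contains $\tau$.
\item There is a piecewise linear bijection $\mu_{\sigma\sigma'}\colon M_\sigma\to M_{\sigma'}$, independent of $(X,D,L)$, that takes $P_\sigma$ to $P_{\sigma'}$. Under a suitable identification $M_{\sigma'}\cong M_\sigma$, it is a nontrivial mutation $\mu_{\gamma,F}$.
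\item The composite of these maps along any closed chain of adjacent chambers is the identity.
\end{enumerate}
\end{thm}

Thus one toric degeneration can be mutated across every facet of its chamber, and the process can be repeated indefinitely. We call the chambers reached in this way a \emph{mutation class}. By (3), their lattices glue to a polyptych lattice as in \cite{EHM24}, possibly with infinitely many charts.

Outside cluster theory, this picture was known in examples. These include the plane with a nodal cubic \cite[Section 6]{LXZ22}, and the surfaces and the Markov threefold studied in \cite{Liu26}, where related work of Peng on del Pezzo surfaces is also discussed. Our theorems apply to every toric special degeneration of every Fano variety.

\begin{cor}\label{cor-fano}
Let $X$ be a klt Fano variety with a special test configuration whose central fiber $X_0$ is toric. Then there is $D\in|-K_X|$ such that $X\setminus D$ is an affine log Calabi--Yau variety and the test configuration comes from an interior point of a chamber. If $X\not\cong X_0$, then the anticanonical polytope of $X_0$ has a nontrivial mutation which is again the anticanonical polytope of a toric special degeneration of $X$.
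\end{cor}

For instance, the cubic threefold $x_1x_2x_3-x_0^3+x_4Q=0$ is smooth for a general quadric $Q$, and scaling $x_4$ degenerates it to a toric Fano variety. It is irrational by \cite{CG72}. So the mutation structure can be present when $U$ contains no open torus at all.

\begin{cor}\label{cor-finite}
If some mutation class is finite, then its chambers cover $U^\trop$. In particular, every lc place of $(X,D)$ is then special.
\end{cor}

In general a single class does not contain all chambers.

\begin{thm}\label{thm-example}
For every $n\ge3$, the affine log Calabi--Yau variety
\[
\{x^2+y^2+z^2+xyz=q+q^{-1}\}\times\bG_m^{n-3}\subseteq\bA^3\times\bG_m^{n-2}
\]
has at least two mutation classes of chambers.
\end{thm}

This example is modeled on the two cluster complexes of the once-punctured torus; see \cite{Zho20}.

\subsection{Wall crossing via torus actions of complexity one}
The closest general result is the wall-crossing theorem of Escobar and Harada \cite{EH22}. Given two adjacent prime cones in the tropicalization of an embedded variety, they relate the two Newton--Okounkov bodies by a piecewise linear map, which Ilten interprets as a generalized mutation in the appendix to their paper. In the opposite direction, \cite{Ilt12} constructs a pencil from a given mutation. In both cases the two sides of the wall are part of the input. Our task is to show that the walls exist and that each has exactly one other side.

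We start from a finite generating set adapted to a toric degeneration. It defines a polyhedral cone of valuations, which we call a \emph{cell}. The mechanism, that an integral common degeneration yields a whole cone of valuations, is that of \cite{KaM19} and \cite[Section 4.3]{XZ25}. A cell depends on the generators and may be smaller than a chamber.

Along a facet of a cell, the degeneration has a torus action of complexity one. The Calabi--Yau condition forces the quotient of its affine part to be $\bG_m$, and forces the fibers over $\bG_m$ to be described by lattice polytopes $F_\lambda$. If all $F_\lambda$ are points, we can improve the generators and enlarge the cell, and this can happen only finitely often. Otherwise, the two punctures of $\bG_m$ give the two adjacent chambers, and the Minkowski sum of the $F_\lambda$ is the polytope $F$ of the mutation.

We note what is not proved here. The neighboring chamber is computed from the ring $\cO(U)$; we do not give a finite combinatorial seed that determines a whole mutation class. We do not describe the special valuations outside all chambers, which exist in the Markov example of \cite{Liu26}. Finally, we leave open whether the number of chambers must be finite when every lc place is special.

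\section{Preliminaries}

The ground field $k$ is algebraically closed of characteristic zero, and valuations are trivial on $k$. For singularities of pairs we refer to \cite{KM98,Kol13}. We keep the notation $(X,D,L)$, and set
\[
K=k(X),\qquad A=\cO(U)=\bigcup_dA_d,\qquad R=\bigoplus_{d\ge0}A_dt^d .
\]

\subsection{Special valuations}\label{ss-special}
The set $U^\trop$ consists of the real valuations of $K$ with log discrepancy zero for $(X,D)$, including the trivial one. It depends only on $U$ \cite[Section 2]{Liu26}. It is closed under pointwise limits, because log discrepancy is lower semicontinuous \cite{JM12}.

For a real valuation $u$ and $0\ne f\in A$, let $\bar f\in\gr_uA$ be the initial form of $f$. Suppose that $\gr_uR=\bigoplus_d(\gr_uA_d)t^d$ is finitely generated. We put $X_u=\Proj\gr_uR$ and $L_u=\mathrm{div}(t)$. A prime divisor on $X$ degenerates to the divisorial part of the subscheme defined by its initial ideal, and we extend this linearly. The degeneration $D_u$ of $D$ has the same support as $L_u$, and its complement is $\Spec\gr_uA$.

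Fix a small rational $\varepsilon>0$ such that all coefficients of $\Delta=D-\varepsilon L$ exceed $\frac12$. Then $(X,\Delta)$ is a klt log Fano pair. A valuation $u\in U^\trop$ is \emph{special} if $\gr_uR$ is finitely generated and $(X_u,\Delta_u)$ is klt. We may replace $L$ by a multiple at any time, keeping $\Delta$ fixed.

\begin{thm}[{\cite[Theorems 1.1 and 1.3]{Liu26}}]\label{thm-liu}
Whether $u\in U^\trop$ is special does not depend on $(X,D,\Delta)$. If $u$ is special and $u'\in U^\trop$ satisfies $u'\ge u$ on $A$, then $u'=u$.
\end{thm}

\subsection{Diagonal bases}
A basis $\{g_i\}$ of a subspace $V\subseteq K$ is \emph{$u$-diagonal} if
\[
u\Big(\sum c_ig_i\Big)=\min\{u(g_i)\mid c_i\ne0\},
\]
or equivalently if the initial forms $\bar g_i$ are linearly independent. This holds whenever the values $u(g_i)$ are distinct. If $\dim V<\infty$, the $u$-diagonal bases are exactly the bases that maximize $\sum_iu(g_i)$.

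The next statement is needed only for Theorem \ref{thm-mutation}(3). It is a weak form of the valuative independence studied in \cite{BL26}.

\begin{lem}\label{lem-simultaneous}
Let $u_1,\dots,u_r\in U^\trop$ be $\bZ$-valued. Then each $A_d$ has a basis that is diagonal for all $u_j$.
\end{lem}

\begin{proof}
The cone over $(X,\Delta)$ is a klt singularity, and the cone over $D-\Delta$ is a $\bQ$-complement of it. For an integer $c\gg0$, the valuations $ft^d\mapsto u_j(f)+cd$ are divisorial lc places centered at the vertex. By \cite[Theorem 3.5 and Proposition 3.6]{Xu21}, the extended multi-Rees algebra of $r$ such places defines a locally stable, hence flat, family over $\bA^r$. Its part of degree $d$ is therefore a finitely generated flat $\bZ^r$-graded module over the polynomial ring. Such a module has a homogeneous basis, which gives the required basis of $A_d$.
\end{proof}

\subsection{Test configurations}
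The following argument is standard; compare \cite[Appendix A]{BLX22}.

\begin{lem}\label{lem-tc}
Let $Y$ be a normal projective variety, $G$ an effective Weil divisor with $K_Y+G\sim_\bQ0$, and $H$ an ample effective Cartier divisor with the same support. Let $u$ be a $\bZ$-valued valuation such that the associated graded ring of $\bigoplus_dH^0(Y,dH)$ is finitely generated and $Y_u$ is normal.
\begin{enumerate}
\item We have $K_{Y_u}+G_u\sim_\bQ0$.
\item If $(Y_u,G_u)$ is lc, then $(Y,G)$ is lc and $u$ is an lc place of it.
\item If $G-\varepsilon H\ge0$ and $(Y_u,G_u-\varepsilon H_u)$ is klt, then so is $(Y,G-\varepsilon H)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cY\to\bA^1$ be the test configuration given by the Rees algebra. Let $\mathcal G$ and $\mathcal H$ be the closures of $G\times\bG_m$ and $H\times\bG_m$. The central fiber $Y_u$ is a principal prime divisor, and $K_\cY+\mathcal G\sim_\bQ0$ away from it. Hence $K_\cY+\mathcal G\sim_\bQ0$, and adjunction gives (1).

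The divisor $\mathcal H=\mathrm{div}(t)$ is $\bQ$-Cartier. Inversion of adjunction \cite[Theorem 4.9]{Kol13} and the $\bG_m$-action give (3). In (2) they show that $(\cY,\mathcal G+Y_u)$ is lc, and hence so is $(Y,G)$.

On a common resolution, the log canonical divisors of $(\cY,\mathcal G+Y_u)$ and $(Y\times\bA^1,G\times\bA^1+Y\times0)$ differ by a multiple of the fiber over $0$. So if $Y_u$ has log discrepancy $c$ for the second pair, then $Y\times0$ has log discrepancy $-c$ for the first. Both pairs are lc, so $c=0$. By \cite[Proposition 4.11]{BHJ17}, $c$ is the log discrepancy of $u$ for $(Y,G)$.
\end{proof}

\section{Cells of special valuations}

In this section we attach a polyhedral cone of valuations to a generating set of a toric degeneration. We show that the whole cone, including its boundary, consists of special valuations (Proposition \ref{prop-face}). We then compare the cones given by different generators.

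\subsection{Standard bases}
It is convenient to allow valuations of higher rank.

\begin{defn}
Let $M\cong\bZ^n$ be a totally ordered group. A valuation $\nu\colon K^\times\to M$ is \emph{polytopal} if there is a rational polytope $P\subseteq M_\bR$, with $0$ in its interior, such that
\begin{equation}\label{eq-polytopal}
\nu(A_d\setminus0)=dP\cap M
\end{equation}
for all sufficiently divisible $d$.
\end{defn}

By Abhyankar's inequality, the residue field of $\nu$ is $k$. Thus $\nu(f)=\nu(g)$ implies $\nu(f-cg)>\nu(f)$ for some $c\in k^\times$.

After replacing $L$ and $P$ by a multiple, we may assume that $P$ is a lattice polytope and that \eqref{eq-polytopal} holds for all $d$. By \cite{BGT97}, we may also assume that the monoid
\[
S=\{(d,m)\in\bN\times M\mid m\in dP\}
\]
is generated in degree one, with quadratic relations.

For $m\in P\cap M$, choose $f_m\in A_1$ with $\nu(f_m)=m$ and $f_0=1$. For arbitrary $m\in M$, take the least $d$ with $m\in dP$, write $m=m_1+\dots+m_d$ with $m_i\in P\cap M$, and put $b_m=f_{m_1}\cdots f_{m_d}$. Then $\{b_m\}_{m\in dP\cap M}$ is a basis of $A_d$ for every $d$. We call $b=\{b_m\}_{m\in M}$ a \emph{standard basis} for $\nu$, with \emph{generators} $f_m$. We have
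\begin{equation}\label{eq-product}
b_mb_{m'}=\sum_{\delta\ge0}c^\delta_{m,m'}\,b_{m+m'+\delta},\qquad c^0_{m,m'}\ne0 .
\end{equation}
Let $\Gamma(b)\subseteq M$ be the monoid generated by all $\delta$ that occur with a nonzero coefficient. Let $\sigma(b)$ be its dual cone in $N_\bR=\Hom(M,\bR)$.

\begin{lem}\label{lem-cell}
Let $b$ be a standard basis.
\begin{enumerate}
\item The monoid $\Gamma(b)$ is generated by a subset of the finite set $(2P-2P)\cap M$, and $\sigma(b)$ is an $n$-dimensional rational polyhedral cone.
\item For $w\in N_\bR$, the formula
\begin{equation}\label{eq-uw}
u_w\Big(\sum c_mb_m\Big)=\min\{\langle w,m\rangle\mid c_m\ne0\}
\end{equation}
defines a valuation if and only if $w\in\sigma(b)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma_0$ be generated by the $\delta$ that occur in products of two generators. These $\delta$ lie in $2P-2P$. We claim that a product $f_{m_1}\cdots f_{m_d}$ with $\sum m_i=m$ lies in the span of the $b_{m+\delta}$ with $\delta\in\Gamma_0$.

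Fix $d$ and use descending induction on $m\in dP\cap M$. If $m_1+m_2=m_1'+m_2'$, then for a suitable $c\in k^\times$ the difference $f_{m_1}f_{m_2}-cf_{m'_1}f_{m'_2}$ is a combination of products of two generators, with values in $m_1+m_2+(\Gamma_0\setminus0)$. The relations of $S$ are quadratic, so finitely many such replacements turn $f_{m_1}\cdots f_{m_d}$ into a multiple of $b_m$. The error terms are products of $d$ generators with values in $m+(\Gamma_0\setminus0)$, and the claim follows.

Hence $\Gamma(b)=\Gamma_0$. Finitely many positive elements of $M$ always lie in an open half-space, since no nontrivial nonnegative integral combination of them vanishes. This proves (1).

The inequality $u_w(fg)\ge u_w(f)+u_w(g)$ holds for all $f,g$ exactly when $w\in\sigma(b)$. Assume this. Among the terms of $f$ of least $w$-weight, let $b_m$ have the smallest index. Choose $b_{m'}$ for $g$ in the same way. By \eqref{eq-product}, only this pair contributes to the coefficient of $b_{m+m'}$ in $fg$. That coefficient is thus nonzero, so equality holds.
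\end{proof}

The map $w\mapsto u_w$ is a homeomorphism from $\sigma(b)$ onto a closed set of valuations, since $\langle w,m\rangle=u_w(b_m)$. We identify the two and call $\sigma(b)$ a \emph{cell}. Its interior and its faces are those of the cone. For $0\neq f\in A$, the function $u\mapsto u(f)$ is concave on every cell.

\begin{lem}\label{lem-toric}
A special valuation of rational rank $n$ is toric. Every toric special valuation is an interior point of a cell.
\end{lem}

\begin{proof}
Let $u$ be special of rational rank $n$. The homogeneous pieces of $\gr_uR$ have dimension at most one. So $X_u$ is a normal toric variety, and $D_u$ is supported on its toric boundary $\partial$. As $(X_u,\Delta_u)$ is klt and the coefficients of $\Delta$ exceed $\frac12$, the divisor $D_u$ is reduced. Degeneration preserves Hilbert polynomials, and on a normal variety the second coefficient determines the degree of the canonical class. Therefore
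\[
D_u\cdot L_u^{n-1}=D\cdot L^{n-1}=-K_X\cdot L^{n-1}=-K_{X_u}\cdot L_u^{n-1}=\partial\cdot L_u^{n-1},
\]
and $D_u=\partial$.

Now let $u$ be any toric special valuation. Then $\gr_uA$ is a Laurent polynomial ring $k[M]$. For divisible $d$, the space $\gr_uA_d$ is spanned by the characters in $dP$, where $P$ is the polytope of $L_u$. The origin is interior to $P$ because $L_u$ has support $\partial$. Characters are units in a graded domain, so they are homogeneous, of degrees $\langle w,m\rangle$ for some $w\in N_\bR$.

Order $M$ by $w$, and break ties by any total group order. Sending $f$ to the least exponent of $\bar f$ defines a polytopal valuation. Choose generators whose initial forms are characters. Then $u=u_w$, and $\langle w,\delta\rangle>0$ for every nonzero $\delta$ that occurs in \eqref{eq-product}. So $w$ is interior.
\end{proof}

\subsection{Degenerations along faces}
Let $\tau$ be a face of $\sigma(b)$. For $u$ in its relative interior, $\gr_uA$ has the basis $\{\bar b_m\}$, and its multiplication is given by the terms of \eqref{eq-product} with $\delta\in\tau^\perp$. This algebra does not depend on $u$, and we denote it by $B^\tau$. It is graded by $M_\tau=M/(M\cap\tau^\perp)$. It is filtered by the spaces $B^\tau_d$ spanned by the $\bar b_m$ with $m\in dP$.

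Let $\lift\colon B^\tau\to A$ be the linear map $\bar b_m\mapsto b_m$. Put
\[
X_\tau=\Proj\bigoplus_dB_d^\tau t^d,\qquad L_\tau=\mathrm{div}(t),\qquad D_\tau=(L_\tau)_{\rm red}.
\]
By the proof of Lemma \ref{lem-cell}, formula \eqref{eq-uw} also defines a valuation $\bar u_w$ on $B^\tau$ for each $w\in\sigma(b)$.

\begin{prop}\label{prop-face}
The variety $X_\tau$ is normal and $B_d^\tau=H^0(X_\tau,dL_\tau)$. The pair $(X_\tau,D_\tau)$ is lc, $K_{X_\tau}+D_\tau\sim_\bQ0$, and every $\bar u_w$ is an lc place of it. Every valuation in $\sigma(b)$ lies in $U^\trop$ and is special. The interior points are toric, with polytope $P$.
\end{prop}

\begin{proof}
Let $w$ be an integral interior point of $\sigma(b)$. Then $\bar u_w$ degenerates $\bigoplus B_d^\tau t^d$ to $k[S]$. So this ring is generated in degree one, and $X_\tau$ degenerates to the normal toric variety $X_P$. Hence $X_\tau$ is normal. By semicontinuity,
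\[
h^0(X_\tau,dL_\tau)\le\#(dP\cap M)=\dim B^\tau_d,
\]
which identifies $B^\tau_d$.

Let $u$ be an integral point in the relative interior of $\tau$. Lemma \ref{lem-tc}(1) gives $K_{X_\tau}+D_u\sim_\bQ0$. Apply it again, to $(X_\tau,D_u)$ and $\bar u_w$. The limit $D_0$ of $D_u$ is then $\bQ$-linearly equivalent to the toric boundary $\partial$ of $X_P$. Its support is $\{t=0\}$, which is all of $\partial$ since $0$ is interior to $P$. So $D_0=\partial$.

By Lemma \ref{lem-tc}(2) and (3), the pair $(X_\tau,D_u)$ is lc with lc place $\bar u_w$, and $(X_\tau,\Delta_u)$ is klt. In particular $D_u=D_\tau$. Lemma \ref{lem-tc}(2), applied to $(X,D)$, now shows that $u\in U^\trop$. Taking limits gives the assertions about lc places for all real points.

It remains to see that an arbitrary $u$ in the relative interior of $\tau$ is special. For each component of $D$, choose finitely many elements of its ideal whose initial forms generate the initial ideal. Let $u'$ be a rational point close to $u$ in the smallest rational subspace containing $u$. The chosen elements have the same initial forms for $u'$ as for $u$. The two initial ideals have the same Hilbert function, so they agree. Thus $(X_u,\Delta_u)=(X_{u'},\Delta_{u'})$ is klt. For $\tau=\sigma(b)$ we have $X_\tau=X_P$, which gives the last assertion.
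\end{proof}

\subsection{Comparing cells}

\begin{lem}\label{lem-compare}
Let $b$ and $b'$ be standard bases, with valuations $u_w$ and $u'_w$.
\begin{enumerate}
\item If they belong to the same polytopal valuation, then their cells have a common interior point.
\item Suppose the cells have a common interior point; here $b$ and $b'$ may come from different compactifications of $U$. Then the two lattices can be identified so that $\sigma(b)\cap\sigma(b')\subseteq N_\bR$ has nonempty interior and $u_w=u'_w$ on it.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expand the finitely many generators of $b$ as
\begin{equation}\label{eq-expand}
f_m=c_mb'_m+\sum_{\delta\ne0}c_{m,\delta}\,b'_{m+\delta},\qquad c_m\ne0 .
\end{equation}
All $\delta$ that occur are positive. Choose $w$ injective on $M$, positive on these $\delta$, and positive on the nonzero elements of $\Gamma(b)$ and $\Gamma(b')$. Then $u'_w(f_m)=\langle w,m\rangle$, and so $u'_w(b_m)=\langle w,m\rangle$ for all $m\in M$. These values are distinct. Hence $b$ is $u'_w$-diagonal and $u'_w=u_w$.

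(2) Let $u$ be a common interior point. Then $\gr_uA$ is a Laurent polynomial ring. Up to scalars, its units are the $\bar b_m$, and they are also the $\bar b'_m$. This identifies the lattices so that $u=u_w=u'_w$ for a single $w$, and \eqref{eq-expand} holds with all $\langle w,\delta\rangle>0$. By the argument of (1) and continuity, the two parametrizations agree near $w$.

Let $W$ be the set of interior points of $\sigma(b)\cap\sigma(b')$ near which they agree. At an interior point in the closure of $W$, the preceding paragraph shows that they agree locally after some identification of lattices. This identification is the one already fixed, because the parametrizations are injective and agree on $W$. So $W$ is open and closed in a convex open set, and the assertion follows.
\end{proof}

The next lemma constructs a cell from a toric degeneration of $X_\tau$. A valuation on $B^\tau$ is \emph{homogeneous} if the value of each element is the least value of its $M_\tau$-homogeneous components.

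\begin{lem}\label{lem-extend}
Let $\bar\nu$ be a homogeneous valuation on $B^\tau$, with values in $M'$, that is polytopal for the filtration $B^\tau_d$. Let $u$ be in the relative interior of $\tau$. Then the composite valuation $\nu'(f)=\bar\nu(\bar f)$ of $u$ and $\bar\nu$ is polytopal, with the same polytope. It has a standard basis whose cell contains all of $\tau$.
\end{lem}

\begin{proof}
Two homogeneous elements $f,g$ with the same value have the same degree, as otherwise $\bar\nu(f-cg)=\bar\nu(f)$ for all $c$. So the degree defines a homomorphism $\pi\colon M'\to M_\tau$. Order $M'$ first by $\langle u,\pi(\cdot)\rangle$ and then by its given order. Then $\nu'$ is a valuation, and $\nu'(A_d\setminus0)=\bar\nu(B^\tau_d\setminus0)$.

As generators take the images under $\lift$ of homogeneous elements of $B^\tau$. Let $b'$ be the resulting standard basis. For every $w$ in the relative interior of $\tau$, the $u_w$-initial form of $b'_m$ is homogeneous with $\bar\nu$-value $m$. So $b'$ is $u_w$-diagonal, with values $\langle w,\pi(m)\rangle$. By Lemma \ref{lem-cell}(2), $u_w$ lies in the cell of $b'$. Since cells are closed, so does all of $\tau$.
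\end{proof}

\section{Walls and mutations}

We now determine the degeneration along a facet. This shows which facets of a cell are true walls, and what lies behind them. The results of the introduction are proved at the end of the section.

\subsection{The degeneration along a facet}
Let $\tau$ be a facet of a cell $\sigma(b)$, with primitive inward normal $\gamma$. A positive multiple of $\gamma$ lies in $\Gamma(b)$, so $\gamma>0$. Fix a splitting $M=M_\tau\oplus\bZ\gamma$. Write $B=B^\tau$, and let $B(\alpha)$ be its piece of degree $\alpha\in M_\tau$. Let $\bar\nu$ be the valuation on $B$ that takes $\sum c_m\bar b_m$ to the least $m$ with $c_m\ne0$. Choose homogeneous elements $\chi^\alpha$ of the fraction field of $B$, multiplicative in $\alpha\in M_\tau$, with $\bar\nu(\chi^\alpha)=\alpha$.

\begin{prop}\label{prop-facet}
We have $B(0)=k[z^{\pm1}]$ with $\bar\nu(z)=\gamma$. There are lattice polytopes $F_\lambda\subseteq\gamma^\perp$ for $\lambda\in k^\times$, almost all equal to $\{0\}$, with the following property. Put $h_\lambda(m)=\min_{w\in F_\lambda}\langle w,m\rangle$ and
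\[
\theta_m=\chi^\alpha z^j\prod_\lambda(1-z/\lambda)^{-h_\lambda(m)}\qquad\text{for }m=\alpha+j\gamma .
\]
Then $\{\theta_m\}_{m\in dP\cap M}$ is a basis of $B_d$ for every $d$. Moreover, $B$ is a Laurent polynomial ring if and only if $F=\sum_\lambda F_\lambda$ is a point.
\end{prop}

\begin{proof}
The torus $T=\Spec k[M_\tau]$ acts on $X_\tau$ with complexity one. Its field of invariant rational functions is $k(C)$ for a smooth projective curve $C$. All $B(\alpha)$ are nonzero, so $k(C)$ is the fraction field of $B(0)$. Thus $C^\circ=\Spec B(0)$ is an open subset of $C$.

On $k(C)$ we have $\bar\nu=\gamma\cdot\ord_{p_0}$ for some $p_0\in C$. The ring $B(0)$ contains functions of every order at $p_0$. Hence $p_0\notin C^\circ$. A nonzero function in $B(0)$ that vanishes at $p_0$ has a pole at another point outside $C^\circ$. So $C^\circ$ has $r\ge2$ punctures.

Let $E$ be a $T$-invariant prime divisor on $X_\tau$. If $\ord_E$ is trivial on $k(C)$, we call $E$ horizontal and put $e_E=0$. In this case $\ord_E$ is given on $B(\alpha)$ by a nonzero linear function of $\alpha$. It takes negative values, so $E\subseteq D_\tau$. Otherwise $\ord_E$ restricts to $e_E\cdot\ord_p$ for some $p\in C$ and $e_E\ge1$, and we say that $E$ lies over $p$. If $p$ is a puncture, then again $E\subseteq D_\tau$.

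Let $\omega$ be a nonzero rational one-form on $C$, and let $\alpha_1,\dots,\alpha_{n-1}$ be a basis of $M_\tau$. The invariant form $\omega\wedge\dlog\chi^{\alpha_1}\wedge\dots\wedge\dlog\chi^{\alpha_{n-1}}$ has order $e_E(\ord_p\omega+1)-1$ along $E$; see \cite{PS11}. Write $\pi^*p=\sum_{E\text{ over }p}e_EE$, and let $\delta_E\in\{0,1\}$ be the coefficient of $E$ in $D_\tau$. We obtain
\[
K_{X_\tau}+D_\tau\sim\pi^*\Big(K_C+\sum_{p\notin C^\circ}p\Big)+\sum_{E\text{ over }C^\circ}(e_E-1+\delta_E)E .
\]
The left side is $\bQ$-linearly trivial by Proposition \ref{prop-face}. The divisors $\pi^*p$ are the fibers of the rational map $X_\tau\dashrightarrow C$, so they have the same positive degree with respect to $L_\tau$. As $2g(C)-2+r\ge0$, both terms on the right have degree zero. Therefore $C=\bP^1$ and $r=2$. Also, every $E$ over $C^\circ$ has $e_E=1$ and is not contained in $D_\tau$.

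Choose a coordinate $z$ with punctures $p_0=0$ and $\infty$. For $E$ over $\lambda\in k^\times$, the map $\alpha\mapsto\ord_E\chi^\alpha$ is a lattice point of $\gamma^\perp$. Let $F_\lambda$ be the convex hull of these points. It is nonempty because $z-\lambda$ is not a unit in $B$. The zeros and poles of a homogeneous function are $T$-invariant, and $B$ is normal. So for $g\in k(z)$, we have $g\chi^\alpha\in B$ if and only if $\ord_\lambda g\ge-h_\lambda(\alpha)$ for all $\lambda$. This means that
\begin{equation}\label{eq-module}
B(\alpha)=k[z^{\pm1}]\,\theta_\alpha .
\end{equation}

Each component $E$ of $D_\tau$ is horizontal or lies over $0$ or $\infty$. In all three cases, $\ord_E(\sum_jc_jz^j\theta_\alpha)$ is the least order of a nonzero term. Hence $B_d=H^0(X_\tau,dL_\tau)$ is spanned by the $\theta_m$ that it contains. Since $\bar\nu(\theta_m)=m$, these are the $\theta_m$ with $m\in dP$.

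If all $F_\lambda$ are points, then $\theta_m\theta_{m'}=\theta_{m+m'}$, so $B=k[M]$. Conversely, suppose that $B$ is spanned by units. Units are homogeneous, so each $B(\alpha)$ contains one, and $\theta_\alpha\theta_{-\alpha}$ is a unit of $k[z^{\pm1}]$. Then $h_\lambda(\alpha)+h_\lambda(-\alpha)=0$ for all $\alpha$ and $\lambda$, so every $F_\lambda$ is a point.
\end{proof}

\subsection{Maximal cells are chambers}
A facet $\tau$ is a \emph{wall} if $B^\tau$ is not a Laurent polynomial ring. A cell is \emph{maximal} if all its facets are walls.

\begin{lem}\label{lem-maximal}
Every cell is contained in a maximal cell with the same polytopal valuation. If a cell $\sigma$ and a maximal cell $\sigma'$, possibly for different compactifications, have a common interior point, then $\sigma\subseteq\sigma'$.
\end{lem}

\begin{proof}
Suppose that a facet $\tau$ of $\sigma(b)$ is not a wall. For $m\in P\cap M$ put $f'_m=\lift(\theta_m)\in A_1$. Then
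\[
f'_m=c_0b_m+\sum_{j>0}c_jb_{m+j\gamma},\qquad c_0\ne0 .
\]
These elements generate a standard basis $b'$ for the same $\nu$ and the same $L$. As $\gamma\ge0$ on $\sigma(b)$, we have $u_w(b'_m)=\langle w,m\rangle=u_w(b_m)$ for all $w\in\sigma(b)$. So $b'$ is $u_w$-diagonal, and $\sigma(b)\subseteq\sigma(b')$.

Along the relative interior of $\tau$, the initial forms of the $b'_m$ are the $\theta_m$, which multiply as characters. Hence the relative interior of $\tau$ is interior to $\sigma(b')$, and the cell has become strictly larger. By Lemma \ref{lem-cell}(1), only finitely many cones occur for a fixed $P$. So after finitely many steps we reach a maximal cell.

For the second assertion, place both cones in $N_\bR$ by Lemma \ref{lem-compare}(2). If $\sigma\not\subseteq\sigma'$, then some interior point $u$ of $\sigma$ lies in the relative interior of a facet of $\sigma'$. The ring $\gr_uA$ is a Laurent polynomial ring, so this facet is not a wall, a contradiction.
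\end{proof}

\begin{lem}\label{lem-geodesic}
Let $v$ be a special valuation of rational rank $n$. Its chamber is the maximal cell that contains $v$ in its interior.
\end{lem}

\begin{proof}
This maximal cell exists and is unique by Lemmas \ref{lem-toric} and \ref{lem-maximal}. Its segments are geodesics by \eqref{eq-uw}, so it is contained in the chamber.

Conversely, let $u_s$ be a geodesic of valuations from $v$ to $u$. The valuation $v$ is itself polytopal, and we replace $L$ by a sufficiently divisible multiple. Each function $s\mapsto u_s(f)$ is continuous. We use the following observation.

\smallskip
\noindent$(*)$ \emph{If $v(f)=v(g)$, and if $u_s(f)$ and $u_s(g)$ are affine in $s$, then $u(f)=u(g)$.}
\smallskip

\noindent Indeed, $v(f-cg)>v(f)$ for some $c\in k^\times$. The same inequality holds for $u_s$ when $s$ is small, and so $u_s(f)=u_s(g)$ for small $s$.

Choose a basis $\{f_m\}$ of $A_1$ that is diagonal for $v$ and $u$, with $v(f_m)=m$. By $(*)$, we have $u(f_0)=u(1)=0$, and $m\mapsto u(f_m)$ respects the quadratic relations of $S$. So $u(f_m)=\langle w,m\rangle$ for some $w\in N_\bR$. Replace $f_0$ by $1$, and let $b$ be a standard basis with these generators. Then $u_s(b_m)$ is affine in $s$, and $u(b_m)=\langle w,m\rangle$.

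Let $\{g_m\}$ be a basis of $A_d$ that is diagonal for $v$ and $u$, with $v(g_m)=m$. By $(*)$, $u(g_m)=u(b_m)$. So $b$ is $u$-diagonal as well, and $u\in\sigma(b)$. Since $v$ is interior to $\sigma(b)$, Lemma \ref{lem-maximal} puts $u$ in the maximal cell.
\end{proof}

Every cell has interior points of rational rank $n$. So the chambers are exactly the maximal cells.

\begin{prop}\label{prop-fan}
Two chambers $\sigma=\sigma(b)$ and $\sigma'=\sigma(b')$ meet in a common face.
\end{prop}

\begin{proof}
Let $u_1,u_2\in\sigma\cap\sigma'$. Let $u$ be their sum in $\sigma$, and $u'$ their sum in $\sigma'$. By concavity on $\sigma'$,
\[
u'(b_m)\ge u_1(b_m)+u_2(b_m)=u(b_m).
\]
So $u'\ge u$ on $A$, and by symmetry $u'=u$. Thus $\sigma\cap\sigma'$ is a convex cone, on which the two linear structures agree. It remains to show that it is a union of faces of each chamber.

Let $u\in\sigma'$ lie in the relative interior of a face $\tau$ of $\sigma$. Choose an interior point $w'$ of $\sigma'$ of rational rank $n$. Using $b'$, it defines a polytopal valuation $\bar\nu$ on $\gr_uA=B^\tau$. By Proposition \ref{prop-face} applied to $b'$, this is an lc place of $(X_\tau,D_\tau)$. A connected group acting on an lc pair fixes every lc place, as one sees on an equivariant log resolution. Applying this to the torus $\Spec k[M_\tau]$ shows that $\bar\nu$ is homogeneous.

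By Lemma \ref{lem-extend}, the composite of $u$ and $\bar\nu$ has a standard basis $b''$ with $\tau\subseteq\sigma(b'')$. The basis $b'$ is standard for the same composite valuation. Lemmas \ref{lem-compare}(1) and \ref{lem-maximal} give $\sigma(b'')\subseteq\sigma'$, so $\tau\subseteq\sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fan}]
Parts (1) and (2) follow from Proposition \ref{prop-face} and Lemmas \ref{lem-toric}, \ref{lem-maximal} and \ref{lem-geodesic}. The first assertion of (3) is Proposition \ref{prop-fan}. By Theorem \ref{thm-liu}, two compactifications have the same special valuations of rational rank $n$. The two chambers of such a valuation contain each other by Lemma \ref{lem-maximal}.
\end{proof}

\subsection{Crossing a wall}

\begin{proof}[Proof of Theorem \ref{thm-mutation}]
Write $\sigma=\sigma(b)$ and use the notation of Proposition \ref{prop-facet}. Since $\tau$ is a wall, $F$ is not a point. Fix $u\in\tau$ of rational rank $n-1$. Its residue field is $k(z)$.

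Give $M$ a new total group order in which $\gamma<0$. The puncture $\infty$ defines a homogeneous valuation on $B$ by
\[
\bar\nu'\Big(\sum_\alpha g_\alpha(z)\chi^\alpha\Big)=\min_\alpha\big(\alpha-\ord_\infty(g_\alpha)\gamma\big).
\]
From the formula for $\theta_m$ we get
\begin{equation}\label{eq-mutation}
\bar\nu(\theta_m)=m,\qquad\bar\nu'(\theta_m)=m-\sum_\lambda h_\lambda(m)\gamma=\mu_{\gamma,F}(m).
\end{equation}
Put $P'=\mu_{\gamma,F}(P)$. The mutation is a positively homogeneous homeomorphism that permutes $M$. So $\bar\nu'(B_d\setminus0)=dP'\cap M$, and $0$ is interior to $P'$. Since $B_dB_e\subseteq B_{d+e}$, the set $P'$ is convex. It is a finite union of rational polytopes, hence a rational polytope. Thus $\bar\nu'$ is polytopal.

Let $\nu'$ be the composite of $u$ and $\bar\nu'$. By Lemmas \ref{lem-extend} and \ref{lem-maximal}, it has a standard basis $b'$ whose cell is a chamber $\sigma'\supseteq\tau$, with polytope $P'$.

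To see that $\sigma'\ne\sigma$, consider $g=\lift(z)$. It is a combination of the $b_{j\gamma}$ with $j\ge1$, so its value is nonnegative on $\sigma$. On the other hand $\nu'(g)=\gamma<0$, so $b'_\gamma$ occurs in $g$. There is $w\in\sigma'$ with $\langle w,\gamma\rangle<0$, because $-\gamma$ and the nonzero generators of $\Gamma(b')$ are positive for the order of $\nu'$. At this $w$ the value of $g$ is negative.

Let $\sigma''=\sigma(b'')$ be any chamber containing $\tau$. By Proposition \ref{prop-fan}, $\tau$ is a facet of it. The basis $b''$ is standard for the composite of $u$ with a place of $k(z)$, namely the place $p_0$ of Proposition \ref{prop-facet} for $b''$. That place is a puncture of $\Spec B(0)$, so it is $0$ or $\infty$. Thus $b''$ shares a polytopal valuation with $b$ or with $b'$. Lemmas \ref{lem-compare}(1) and \ref{lem-maximal} give $\sigma''=\sigma$ or $\sigma''=\sigma'$. This proves (1).

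Define $\mu_{\sigma\sigma'}$ by $\bar\nu(\theta_m)\mapsto\bar\nu'(\theta_m)$. By \eqref{eq-module}, the $\theta_m$ are, up to scalars, all the generators of the $B(0)$-modules $B(\alpha)$. So this map depends only on $\gr_uA$ and the two punctures. Together with \eqref{eq-mutation}, this proves (2).

For (3), let $\sigma_0,\dots,\sigma_r=\sigma_0$ be a closed chain of adjacent chambers, and let $d$ be sufficiently divisible. For each $i$, choose integral generators $\rho_{ij}$ of the cone $\sigma_i$, and let $v_i=\sum_j\rho_{ij}$. By Lemma \ref{lem-simultaneous}, some basis $\mathcal B$ of $A_d$ is diagonal for all $\rho_{ij}$ and all $v_i$. So the identity
\begin{equation}\label{eq-sum}
\sum_{g\in\mathcal B}w(g)=\sum_{m\in dP_{\sigma_i}\cap M_{\sigma_i}}\langle w,m\rangle
\end{equation}
holds for $w=\rho_{ij}$ and for $w=v_i$.

By concavity, $v_i(g)\ge\sum_j\rho_{ij}(g)$, and \eqref{eq-sum} forces equality for each $g\in\mathcal B$. Hence $w\mapsto w(g)$ is linear on $\sigma_i$, say equal to $\langle w,m_i(g)\rangle$. Then \eqref{eq-sum} holds on all of $\sigma_i$, so $\mathcal B$ is diagonal there. It follows that $m_i$ is a bijection from $\mathcal B$ to $dP_{\sigma_i}\cap M_{\sigma_i}$.

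Now apply the first part of the proof to $\sigma=\sigma_i$ and $\sigma'=\sigma_{i+1}$. The $u$-initial form of $g\in\mathcal B$ is $\sum_{j=0}^{e}c_j\theta_{m+j\gamma}$ for some $m$ and some $e=e(g)\ge0$, with $c_0c_e\ne0$. Therefore
\[
m_i(g)=m,\qquad m_{i+1}(g)=\mu_{\gamma,F}(m+e\gamma).
\]
So both $g\mapsto m$ and $g\mapsto m+e\gamma$ are bijections onto $dP\cap M$. Summing over $g$ shows that every $e(g)$ is zero. Thus $m_{i+1}=\mu_{\sigma_i\sigma_{i+1}}\circ m_i$. The composite along the chain fixes $dP_{\sigma_0}\cap M_{\sigma_0}$ pointwise, and these sets exhaust $M_{\sigma_0}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fano}]
Let $\cX\to\bA^1$ be the test configuration. Maximal tori of $\mathrm{Aut}(X_0)$ are conjugate, so we can choose the toric structure on $X_0$ so that its torus contains the induced $\bG_m$-action. Let $\partial$ be the toric boundary.

The sheaf $\cO_\cX(-K_\cX)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM98}, so it restricts to $\cO_{X_0}(-K_{X_0})$. By Kawamata--Viehweg vanishing, the section defining $\partial$ lifts to $\cX$, and we may take the lift to be a $\bG_m$-eigenvector. Its divisor is the closure of $D\times\bG_m$ for some $D\in|-K_X|$. Let $L$ be a Cartier multiple of $D$. By Lemma \ref{lem-tc}, the pair $(X,D)$ is lc, $X\setminus D$ is klt, and the valuation of $\cX$ is a toric special lc place. So it is interior to a chamber $\sigma$.

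If $\sigma$ has no facet, then the trivial valuation is interior to it, and $X\cong X_0$. Otherwise we apply Theorem \ref{thm-mutation}. Since $L$ is a multiple of $D$, both polytopes are anticanonical after the same rescaling.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-finite}]
We may assume $n\ge2$. Since a chamber exists, the cone complex $U^\trop$ of a dlt modification has dimension $n$. By \cite[Theorem 4.40]{Kol13} and \cite{KX16}, it is pure, each $(n-1)$-cone lies in at most two $n$-cones, and the $n$-cones are connected through $(n-1)$-cones. So it has a dense open subset $W$ that is a connected $n$-manifold and contains all points of rational rank $n$.

Let $Z$ be the union of the chambers in the finite class, and $Z'$ the union of their faces of codimension at least two. Both are closed. By Theorems \ref{thm-fan} and \ref{thm-mutation}, $Z\setminus Z'$ is an $n$-manifold. By invariance of domain, its intersection with $W$ is open in $W\setminus Z'$. This intersection is also nonempty and closed in $W\setminus Z'$. A closed subset of dimension at most $n-2$ does not disconnect an $n$-manifold, so $W\setminus Z'\subseteq Z$. Taking closures gives $Z=U^\trop$.
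\end{proof}

\subsection{Two mutation classes}
Consider the sextic double solid
\[
X=\big\{q\big(xyz+t(x^2+y^2+z^2)-q\big)=t^6\big\}\subseteq\bP(1,1,1,1,3),
\]
where $q$ has degree three, and let $D=L=\{t=0\}$. Then $K_X+D\sim0$, and $U=X\setminus D$ is the threefold of Theorem \ref{thm-example}.

Give $x,y,z,t,q$ the weights $-1,-1,-1,0,3$. They degenerate $X$ to the normal toric variety $\{qxyz=t^6\}$, and $D$ to its boundary. So $X$ is normal, and the weights define a valuation $u_+$. By Lemma \ref{lem-tc}, $U$ is an affine log Calabi--Yau variety and $u_+$ is a toric special valuation. It satisfies $u_+(q)=3$. The automorphism $q\mapsto q^{-1}$ of $U$ gives another toric special valuation $u_-$, with $u_-(q)=-3$.

\begin{lem}\label{lem-descent}
Let $u\in U^\trop$ be $\bZ$-valued with $u(q)=0$. Then $u(f)\le0$ for all nonzero $f\in\cO(U)$.
\end{lem}

\begin{proof}
We may assume that $u$ is a positive multiple of $\ord_E$ for a divisor $E$ over $X$. The sheaf $\omega_X(D)$ is generated by
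\[
\Omega=\frac{dx\wedge dy\wedge dq}{q(xy+2z)},
\]
which has a simple pole along $E$. The form
\[
\dlog x\wedge\dlog y\wedge\dlog q=\Big(1+\frac{2z}{xy}\Big)\Omega
\]
has at most a simple pole along $E$. Its polar part is $\dlog\bar x\wedge\dlog\bar y\wedge\dlog\bar q$. Put $(a,b,c)=-(u(x),u(y),u(z))$. It follows that $c\le a+b$, and that $\bar x,\bar y,\bar q$ are algebraically independent if $c<a+b$. The same holds after permuting $x,y,z$. In particular $a,b,c\ge0$.

The Vieta involution $z\mapsto z'=-xy-z$ and the permutations of $x,y,z$ are automorphisms of $U$ that fix $q$. So we may assume that $a+b+c$ is minimal in the orbit of $u$, and that $a\le b\le c$. If $c=0$, then $u$ has a center on the klt variety $U$, which is impossible. So $c>0$.

Put $c'=-u(z')$. Minimality gives $c'\ge c$, while $zz'=x^2+y^2-q-q^{-1}$ gives $c+c'\le2b$. Thus $c=c'=b$. Now $z+z'=-xy$ gives $a=0$. Since $a<b+c$, the forms $\bar y,\bar z,\bar q$ are algebraically independent.

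The source of the natural map
\[
k[x,y,z,q^{\pm1}]/(y^2+z^2+xyz)\to\gr_u\cO(U)
\]
is a three-dimensional domain, so the map is injective. Represent $f$ by a polynomial whose degree $e$ in $(y,z)$ is as small as possible. Its part of degree $e$ is not divisible by $y^2+z^2+xyz$. Hence $u(f)=-be\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-example}]
Compactify $U\times\bG_m^{n-3}$ by $X\times(\bP^1)^{n-3}$. A product log resolution shows that its lc places are the valuations
\[
(u,\xi)\colon\ \sum_mf_m\chi^m\mapsto\min_m\big(u(f_m)+\langle\xi,m\rangle\big),\qquad u\in U^\trop,\ \xi\in\bR^{n-3},
\]
where $f_m\in\cO(U)$ and the $\chi^m$ are the characters of $\bG_m^{n-3}$.

Let $\sigma$ be a chamber. The values of $q$ and $q^{-1}$ are both concave on $\sigma$, so the value of $q$ is an integral linear function on it. Let $Z\subseteq\sigma$ be the zero set of this function, and let $(u,\xi)$ be an integral point of $Z$. By Lemma \ref{lem-descent}, we have $(u,\xi)\le(u_{\rm triv},\xi)$ on regular functions, where $u_{\rm triv}$ is the trivial valuation. As $(u,\xi)$ is special, Theorem \ref{thm-liu} forces $u=u_{\rm triv}$. By density the same holds on all of $Z$. So the points of $Z$ have rational rank at most $n-3$, and $\dim Z\le n-3$.

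Consequently the value of $q$ does not change sign on $\sigma$, and it does not vanish identically on any facet. Its sign is therefore constant on each mutation class. The toric special valuations $(u_+,0)$ and $(u_-,0)$ lie in chambers of opposite signs.
\end{proof}

\end{document}
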